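\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\les}{\lesssim}
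\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Chaos for the weakly damped SNLS]
{Chaos for the weakly damped stochastic nonlinear Schr\"odinger equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing or defocusing cubic Schr\"odinger equation on the circle with damping $\gamma$ and an additive noise of amplitude $\sqrt{\gamma\vt}$, white in time and with a power law spectrum in space. For $\gamma\ll\vt\ll1/\log(1/\gamma)$, we prove that the dynamics is chaotic: for every initial datum and every nonzero tangent vector, the linearized flow almost surely grows exponentially, at a rate comparable to $\gamma^{1/3}\vt^{2/3}$. For $\vt\ll\gamma$ it decays, so the onset of chaos is located up to a constant factor. All Fourier modes are forced and no truncation is made.
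\end{abstract}

\maketitle

\section{Introduction}

\subsection{The damped and driven Schr\"odinger equation}
This paper concerns the sensitivity to initial data of the weakly damped stochastic nonlinear Schr\"odinger equation (SNLS)
\begin{equation}\label{SNLS}
\begin{cases}
du=\big(i\partial_x^2u-2i\kappa|u|^2u-\gamma u\big)\,dt+\sqrt{\gamma\vt}\,\phi\,dW,\\
u|_{t=0}=u_0\in H^k(\T),
\end{cases}
\end{equation}
on $\T=\R/\Z$. Here $\kappa=\pm1$, $\gamma\in(0,\frac12)$ is the damping, and the temperature $\vt>0$ is the typical size of $|u|^2$. We write $W=\sum_{n\in\Z}\beta_ne_n$, where $e_n(x)=e^{2\pi inx}$ and the real and imaginary parts of the $\beta_n$ are independent standard Brownian motions. The operator $\phi$ is given by $\phi e_n=\phi_ne_n$, and we assume throughout that
\begin{equation}\label{phi}
\phi_n\sim\jb n^{-a},\qquad k+\tfrac12<a\le k+1,\qquad k\ge1\text{ an integer}.
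\end{equation}
Thus $\phi$ is Hilbert--Schmidt from $L^2$ to $H^k$. An example is $\phi=(1-\partial_x^2)^{-a/2}$ for any integer $a\ge2$.

An infinitesimal perturbation $w_0\in L^2(\T)$ of the datum evolves by
\begin{equation}\label{lin}
\partial_tw=i\partial_x^2w+A(u)w-\gamma w,\qquad A(u)w:=-2i\kappa\big(2|u|^2w+u^2\overline w\big).
\end{equation}
We write $w(t)=J_tw_0$. The dynamics is called \emph{chaotic} if the top Lyapunov exponent, that is, the exponential growth rate of $J_t$, is positive. Our aim is to decide when this happens.

Much is known about the evolution of the \emph{law} of solutions to damped Schr\"odinger equations. Debussche and Odasso \cite{DO} proved polynomial mixing on an interval. Recent mixing results include those of Chen, Xiang and Zhang \cite{CXZ} for bounded noise on two modes, Nersesyan and Pan \cite{NP} on the line, and Liu, Lu and Shi \cite{LLS} in dimension three. Mixing does not determine the sign of the Lyapunov exponent: the linear equation mixes, and its exponent is $-\gamma$. For deterministic forcing, Li, McLaughlin, Shatah and Wiggins \cite{LMSW} constructed homoclinic orbits, but these do not describe typical trajectories.

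In finite dimensions, it is classical that noise can turn a shear into exponential growth; see Pinsky and Wihstutz \cite{PW}, Baxendale and Goukasian \cite{BG}, and Chemnitz and Engel \cite{CE}. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} gave a general method for weakly damped systems, which also covers Galerkin truncations of the two-dimensional Navier--Stokes equations \cite{BPS}. It bounds the product of the exponent and the dimension from below, so it does not pass to the PDE. For the untruncated Navier--Stokes equations, Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY} obtained a lower bound which is finite but negative. We know of no earlier result giving a positive exponent for \eqref{SNLS}.

Our a priori bounds on $u$ use It\^o's lemma as in the scheme by which Cheung and Mosincat \cite{CM}, following de Bouard and Debussche \cite{dBD}, solve SNLS globally on tori. They work on short intervals, stopping the solution when a suitable norm becomes large. They then chain these intervals by applying It\^o's lemma and the Burkholder--Davis--Gundy (BDG) inequality to conserved quantities of the deterministic equation, for which the Hamiltonian terms cancel. The same cancellation holds for the \emph{differentials} of conserved quantities, evaluated on $w$. Up to small drifts these are martingales, and lower bounds on their quadratic variations force $w$ to grow.

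\subsection{Main results}
Set
\[
\Lambda:=\gamma^{1/3}\vt^{2/3}.
\]

\begin{theorem}[Chaos]\label{thm:chaos}
Assume \eqref{phi}. There exist $c_0,C_0>0$, depending only on $\phi$, with the following property. If
\begin{equation}\label{range}
C_0\gamma\le\vt\le\frac{c_0}{\log(1/\gamma)},
\end{equation}
then for every $u_0\in H^k(\T)$ and every nonzero $w_0\in L^2(\T)$, almost surely,
\[
c_0\Lambda\le\liminf_{t\to\infty}\frac1t\log\|J_tw_0\|_{L^2}
\le\limsup_{t\to\infty}\frac1t\log\|J_tw_0\|_{L^2}\le C_0\Lambda .
\]
The lower bound also holds with $H^{-k}$ in place of $L^2$.
\end{theorem}

In particular, every stationary measure of \eqref{SNLS} on $H^k$ has a positive top Lyapunov exponent in the range \eqref{range}. The following elementary complement shows that the left endpoint of this range has the right order.

\begin{theorem}[Stability below the threshold]\label{thm:stable}
Assume \eqref{phi}. There exists $c_0>0$ such that, if $\vt\le c_0\gamma$, then for every $u_0\in H^k(\T)$, almost surely,
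\[
\limsup_{t\to\infty}\frac1t\log\|J_t\|_{L^2\to L^2}\le-\frac\gamma2 .
\]
\end{theorem}

For instance, let the noise amplitude be $\gamma^\alpha$ and let $\gamma$ be small. The exponent is negative for $\alpha>1$. For each $\frac12<\alpha<1$ it is positive and of order $\gamma^{(4\alpha-1)/3}$.

The difficulty in infinite dimensions is that the tangent vector could escape to high frequencies, where it does not grow, while its remaining components cancel the instability of the low modes. Two observations exclude this. First, the differential of the mass has quadratic variation proportional to $\int\|\phi w\|_{L^2}^2dt$. Measured in $H^{-a}$, every tangent vector therefore drives this one scalar, and through it the phases of all modes. Second, a sufficiently large group of modes with nearly equal amplitudes is unstable whatever the rest of the system does (Lemma~\ref{lem:lyap}). Thus we never need an invariant measure for the projective process.

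\begin{remark}
The power $\gamma^{1/3}$ comes from the rescaling in \cite{PW}. The idea that a noise with polynomially decaying spectrum keeps a tangent vector from escaping to high frequencies appears, for parabolic equations, in \cite{HPRY}. It\^o calculus in Birkhoff coordinates was used by Kuksin and Piatnitski \cite{KP} to average the damped and driven KdV equation.
\end{remark}

\begin{remark}
The range \eqref{range} falls short of the regime of fixed $\vt$, which is the scaling of \cite{BBPS}, by a logarithm. The reason is that we use Birkhoff coordinates only near the origin. We do not treat fixed $\vt$, degenerate noise, or higher dimensions.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:det} collects the deterministic tools. In Section~\ref{sec:apriori} we derive a priori bounds on $u$ and $w$. Section~\ref{sec:local} proves expansion on time intervals of length comparable to $\Lambda^{-1}$. The theorems are proved in Section~\ref{sec:global}.

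\subsection*{Notations}
We write $\jb n=(1+n^2)^{1/2}$ and denote the $H^s(\T)$-norm by $\|\cdot\|_s$. A function $u$ is identified with its Fourier coefficients $(u_n)$. All spaces are regarded as real Hilbert spaces, $(f,g)=\int f\overline g\,dx$, and $D$ is the real derivative. Constants depend only on $\phi$ unless indicated by subscripts. We put
\[
M:=\|u\|_0^2,\qquad m:=\re(u,w),\qquad Y:=1+\vt^{-1/2}\|u\|_k,
\]
and $\av f:=\limsup_{t\to\infty}\frac1t\int_0^tf(u(t'))\,dt'$. The \emph{Hamiltonian flow} is the system \eqref{SNLS}, \eqref{lin} with $\gamma=0$. Since $A(u)$ is bounded on $L^2$, a nonzero solution of \eqref{lin} never vanishes.

For a process $X$ in a Hilbert space, $dX=\cO(b)$ means that $dX=F\,dt+G\,dW$ with $\|F\|+\|G\|_{\rm HS}\les b$. In this case the BDG inequality gives
\begin{equation}\label{BDG}
\EE\sup_{t\le T}\|X(t)-X(0)\|^q\les_qT^{q-1}\,\EE\int_0^Tb^q\,dt,\qquad q\ge2,\quad T\ge1 .
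\end{equation}
If $X$ does not vanish and $b\ge1$, It\^o's lemma shows that
\begin{equation}\label{logito}
dX=\cO(b\|X\|)\quad\Longrightarrow\quad d\log\|X\|=\cO(b^2).
\end{equation}

\section{Conservation laws and normal forms}\label{sec:det}

\subsection{A coercive conservation law}

\begin{lemma}\label{lem:E}
There is a continuous polynomial $\cE$ on $H^k$, conserved by the Hamiltonian flow, such that
\[
\cE(u)\sim\|u\|_k^2+\|u\|_0^{4k+2},\qquad D\cE(u)[u]\ge\cE(u),
\]
and, for $\|f\|_k\le1$,
\[
|D\cE(u)[f]|^2\les\cE(1+\cE),\qquad |D^2\cE(u)[f,f]|\les1+\cE .
\]
\end{lemma}

\begin{proof}
The cubic equation conserves a functional $\|\partial_x^ku\|_0^2+\sum_{j=2}^{k+1}R_j(u)$, where $R_j$ is a combination of integrals of monomials of degree $2j$ with $2(k+1-j)$ derivatives; see \cite{GK,Zh}. The Gagliardo--Nirenberg and Young inequalities give $|R_j|\le\delta\|u\|_k^2+C_\delta\|u\|_0^{4k+2}$ for each $\delta>0$. Adding a large multiple of $M+M^{2k+1}$ yields the first two properties.

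The polynomial $t\mapsto\cE(u+tf)$ has bounded degree and is $O(1+\cE(u))$ on $[-1,1]$. Hence its coefficients are $O(1+\cE(u))$. When $\cE\le1$, we also have $|D\cE(u)[f]|\les\|u\|_k\les\cE^{1/2}$.
\end{proof}

\subsection{Birkhoff coordinates}
Let $\ell^{1,2}$ be the sequence space with norm $\sum\jb n^2|I_n|$. We use the following known result.

\begin{lemma}[Birkhoff coordinates]\label{lem:birk}
There is a real analytic diffeomorphism $\Phi$ between neighborhoods of $0$ in $H^k$, with $\Phi(0)=0$ and $D\Phi(0)=\mathrm{Id}$, such that:

\noindent\textup{(i)} $\Phi$ preserves the symplectic form $\im(\cdot,\cdot)$, and $\Phi^{-1}-\mathrm{Id}$ is analytic with values in $H^{k+1}$.

\noindent\textup{(ii)} The actions $I_n=|\Phi_n|^2$ satisfy $\sum I_n=M$. The Hamiltonian $\int|\partial_xu|^2+\kappa|u|^4\,dx$ is an analytic function $H(I)$ near $0\in\ell^{1,2}$. Thus $\partial_t\Phi_n=-i\omega_n\Phi_n$ along the Hamiltonian flow, where $\omega_n=\partial H/\partial I_n$.

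\noindent\textup{(iii)} We have $\omega_n=4\pi^2n^2+4\kappa M+\omega_n^*$, where $I\mapsto(\jb n\omega_n^*)_n$ is analytic from a neighborhood of $0\in\ell^{1,2}$ into $\ell^\infty$, and $\partial_{I_\ell}\omega_n^*(0)=-2\kappa\delta_{n\ell}$.
\end{lemma}

For $\kappa=1$, the coordinates are constructed in \cite{GK}. The smoothing property and the frequency asymptotics are due to Kappeler, Schaad and Topalov \cite{KST1,KST2}. These statements are collected in \cite[Section~3.1]{BKM}. The value of $\partial_{I_\ell}\omega_n^*(0)$ is read off from the resonant part $2M^2-\sum|u_n|^4$ of $\int|u|^4dx$.

The case $\kappa=-1$ follows by analytic continuation; compare \cite{KLTZ}. Indeed, the defocusing map $\Phi$ commutes with the rotations generated by $M$, so it is odd. For small $u$, the maps $\kappa^{-1/2}\Phi^{\pm1}(\kappa^{1/2}u)$ and $\kappa^{-1}H(\kappa I)$ are therefore power series in $\kappa$ which converge for $|\kappa|\le2$. All identities in the lemma hold for $\kappa>0$ by scaling, and hence for $\kappa=-1$.

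We now regard $\omega_n^*$ as a function of $u$ and extend the differentials to $H^{-a}$.

\begin{lemma}\label{lem:dual}
There is $\rho>0$ such that the following holds for $\|u\|_k<2\rho$. The map $u\mapsto D\Phi(u)$ takes values in the bounded operators on $H^{-a}$, its first three derivatives are bounded, and
\[
\|D\Phi(u)w\|_{-a}\sim\|w\|_{-a},\qquad\|\Phi(u)\|_k\sim\|u\|_k .
\]
The map $u\mapsto D\omega_n^*(u)$, with values in $(H^{-a})^*$, and its first three derivatives are $O(\jb n^2)$. Moreover,
\begin{equation}\label{taylor}
D\omega_n^*(u)w=-4\kappa\re(\overline{u_n}w_n)+O\big(\jb n^2\|u\|_k^2\|w\|_{-a}\big).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\mathsf K(u)=D\Phi(u)^{-1}-\mathrm{Id}:H^k\to H^{k+1}$ is analytic in $u$ and vanishes at $0$. Since $\Phi$ is symplectic, $D\Phi=\mathrm{Id}-i\mathsf K^*i$, where the adjoint is taken with respect to $\re(\cdot,\cdot)$. As $\mathsf K^*$ maps $H^{-k-1}$ to $H^{-k}$, the claims on $\Phi$ follow for small $\rho$.

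The Hessian of $H$ is symmetric, so $\partial_{I_\ell}\omega_n^*=\partial_{I_n}\omega_\ell^*$. Hence
\[
D\omega_n^*(u)w=2\re\sum_\ell\partial_{I_n}\omega_\ell^*(I)\,\overline{\Phi_\ell(u)}\,(D\Phi(u)w)_\ell .
\]
By Lemma~\ref{lem:birk}(iii) and Cauchy's estimates, $I\mapsto(\jb\ell\partial_{I_n}\omega_\ell^*)_\ell\in\ell^\infty$ and its derivatives are $O(\jb n^2)$ near $0$. Also, $\sum\jb\ell^{-1}|f_\ell||g_\ell|\les\|f\|_k\|g\|_{-a}$ because $a\le k+1$. This gives the bounds, and \eqref{taylor} is Taylor's formula.
\end{proof}

From now on, $\cB:=\{\|u\|_k\le\rho\}$.

\subsection{A trilinear estimate}
Outside $\cB$ we use one Poincar\'e--Dulac normal form step, in the spirit of \cite{Sh,ET}. The $n$th coefficient of $A(u)w$ is a sum over $n=n_1-n_2+n_3$, in which $w$ occupies one of the three positions. With $j=n-n_1$ and $\ell=n-n_3$,
\[
n^2-n_1^2+n_2^2-n_3^2=2j\ell .
\]
Given $L\ge0$, split $A=A^0+A^{\le}+A^{>}$ according to $j\ell=0$, $0<|j\ell|\le L$ and $|j\ell|>L$. Then
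\begin{equation}\label{res}
(A^0w)_n=-2i\kappa\big(2Mw_n+4mu_n-2|u_n|^2w_n-u_n^2\overline{w_n}\big).
\end{equation}
Let $B(u)$ be obtained from $A^>(u)$ by dividing each term by $8\pi^2ij\ell$. Along the Hamiltonian flow,
\begin{equation}\label{homological}
\partial_tB=A^>+[i\partial_x^2,B]+B',\qquad B':=DB(u)[-2i\kappa|u|^2u].
\end{equation}

\begin{lemma}\label{lem:tri}
Let $1\le s\le k+1$. Uniformly in $L$,
\begin{equation}\label{tri}
\|B(u)w\|_{1-s}\les\|u\|_k^2\|w\|_{-s}.
\end{equation}
For $L\ge1$, we also have
\begin{equation}\label{easy}
\begin{gathered}
\|A^>w\|_{-k}+L\|Bw\|_{-k}\les\|u\|_k^2\|w\|_{-k},\\
\|A^\le w\|_{-a}\les L^a\|u\|_k^2\|w\|_{-a}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We may replace all Fourier coefficients by their moduli. Let $n_*$ be the frequency of $w$, and let $N$ be the larger of the values of $\jb\cdot$ at the frequencies of the two factors $u$. For \eqref{tri} we must estimate the multiplier
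\[
\mathsf s=\jb n^{1-s}\jb{n_*}^s|j\ell|^{-1}.
\]
Any two of $n,n_1,n_2,n_3$ differ by at most $2|j\ell|$. We use that $H^1\subset\ell^1$.

\noindent\textbf{Case 1:} $\jb{n_*}\ge10N$. Then $\jb n\sim\jb{n_*}\les|j\ell|$, so $\mathsf s\les1$. We apply Young's inequality with both factors $u$ in $\ell^1$.

\noindent\textbf{Case 2:} $\jb{n_*}<10N$ and $\jb{n_*}\le2\jb n$. Then $\mathsf s\les N|j\ell|^{-1}$. We apply the Cauchy--Schwarz inequality in $(j,\ell)$, using $\sum_{j\ell\ne0}|j\ell|^{-2}<\infty$.

\noindent\textbf{Case 3:} $2\jb n<\jb{n_*}<10N$. Then $|j\ell|\gtrsim\jb{n_*}$, so
\[
\mathsf s\les\big(\jb{n_*}/\jb n\big)^{k}\les N^k\jb n^{-1}.
\]
We conclude by $\ell^2*\ell^2*\ell^1\subset\ell^\infty$ and $\jb n^{-1}\in\ell^2$.

The first bound in \eqref{easy} is dual to the algebra property of $H^k$. The second follows from Young's inequality, since $|n-n_*|\le2L$ in $A^\le$.
\end{proof}

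Since $B$ is quadratic in $u$, polarization gives the corresponding bounds for $DB$ and $D^2B$.

\section{A priori bounds}\label{sec:apriori}

Throughout this section, $\vt$ is smaller than a constant depending on $\phi$. Let $\{f_j\}$ enumerate the functions $\phi_ne_n$ and $i\phi_ne_n$, so that $\sum\|f_j\|_k^2<\infty$. Set
\[
\cL F:=-D_uF[u]-D_wF[w]+\frac\vt2\sum_jD_u^2F[f_j,f_j].
\]

\begin{lemma}[It\^o's lemma]\label{lem:ito}
Let $\mathcal U$ be $H^k$ or an open ball in it. Let $F$ be a scalar function on $\mathcal U\times L^2$ whose derivatives up to order three are bounded on bounded sets. Suppose that $\partial_tF=G$ along smooth solutions of the Hamiltonian flow, with $G$ continuous on $\mathcal U\times L^2$. Then, as long as $u$ remains in $\mathcal U$,
\[
dF=(G+\gamma\cL F)\,dt+\sqrt{\gamma\vt}\,D_uF[\phi\,dW].
\]
\end{lemma}

\begin{proof}
If $u_0$, $w_0$ and $\phi$ are truncated in frequency, the solutions are smooth in $x$, and this is the usual formula. Since $H^k$ is an algebra, the local solution $(u,w)\in C_t(H^k\times L^2)$ depends continuously on the data and on the stochastic convolution in $C_tH^k$. The truncated convolutions converge in probability. We stop at the exit from a smaller ball and pass to the limit.
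\end{proof}

For sequence-valued $F$, we apply the lemma to each coefficient.

\subsection{Bounds on the solution}

\begin{proposition}\label{prop:theta}
There is $c_1>0$ such that $\Theta:=(1+\cE)^{c_1/\vt}$ satisfies
\begin{gather}
\sup_{t\ge0}\EE\,\Theta(u(t))\les\Theta(u_0),\qquad
\PP\Big(\sup_{t\le1/\gamma}\Theta(u(t))\ge R\Big)\les\frac{\Theta(u_0)}R,\label{moment}\\
\av\Theta\les1,\qquad\log(1+\|u(t)\|_k)=o(t)\qquad\text{almost surely}.\label{average}
\end{gather}
In particular, solutions are global. Moreover, $Y^q\les_q\Theta$ for $2\le q\le c_1/\vt$, and $\Theta\ge e^{c/\vt}$ when $\|u\|_k\ge\rho$.
\end{proposition}

\begin{proof}
Let $p=c_1/\vt$ and $\mathsf e=\cE/(1+\cE)$. By Lemma~\ref{lem:E}, for small $c_1$,
\[
\cL\Theta\le p\,\Theta\,(-\mathsf e+C\vt+Cp\vt\mathsf e)\le\Theta\,(1-p\mathsf e/2).
\]
If $p\mathsf e\ge4$, this is at most $-\Theta$. Otherwise $\cE\les1/p$ and $\Theta\les1$. Hence $\cL\Theta\le-\Theta+C$, and the same holds for $\Theta^2$. By Lemma~\ref{lem:ito} with $G=0$,
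\begin{equation}\label{dtheta}
d\Theta\le\gamma(C-\Theta)\,dt+dZ,
\end{equation}
where $Z$ is a local martingale with $d\jb Z\les_\vt\Theta^2dt$. Optional stopping gives \eqref{moment}.

The bound for $\Theta^2$ shows that $\EE\jb Z_t=O(t)$, so $Z_t/t\to0$ almost surely. Integrating \eqref{dtheta} gives $\av\Theta\le C$. The second claim in \eqref{average} follows from \eqref{moment}, the Markov property and the Borel--Cantelli lemma. Finally, Bernoulli's inequality gives $\Theta\ge(1+p\cE/q)^q\gtrsim_qY^q$, and the last claim holds because $\cE\gtrsim\|u\|_k^2$.
\end{proof}

We next show that a given action is rarely small.

\begin{lemma}\label{lem:small}
For $n\in\Z$ and $0<r<1$, let $S_{n,r}=\{u\in\cB:I_n\le\vt r^2\}$. If $\vt$ is small depending on $r$, then $\av\ind_{S_{n,r}}\les r^2\phi_n^{-2}$ almost surely.
\end{lemma}

\begin{proof}
Let $\psi(z)=\log(r^2+|z|^2)$ and $z_n=\vt^{-1/2}\Phi_n(u)$. Consider the conserved quantity $F=\chi(\cE)\psi(z_n)$, where $\chi$ is smooth, equals $1$ near $0$, and is such that $\chi(\cE)$ is supported in $\cB$. Where $\chi(\cE)$ is locally equal to $1$, the identity $D\Phi(0)=\mathrm{Id}$ gives
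\[
\cL F=-z_n\cdot\nabla\psi(z_n)+\tfrac12\phi_n^2\Delta\psi(z_n)+O_r(\vt^{1/2}Y^2).
\]
Elsewhere $|\cL F|\les_rY$ and $\vt^{1/2}Y\gtrsim1$. Since $z\cdot\nabla\psi\le2$ and $\Delta\psi=4r^2(r^2+|z|^2)^{-2}$, we obtain everywhere
\[
\cL F\ge\frac{\phi_n^2}{2r^2}\ind_{S_{n,r}}-2-C_r\vt^{1/2}Y^2 .
\]
As $F$ and $DF$ are bounded, Lemma~\ref{lem:ito} shows that the time average of $\cL F$ tends to zero almost surely. We conclude by \eqref{average}.
\end{proof}

\subsection{Bounds on the linearized flow}
The solution $u$ does not belong to $H^a$, so $\|w\|_{-a}$ does not control $m$. This turns out to be the only obstruction to estimating \eqref{lin} in $H^{-a}$. Set
\[
\cN_0^2:=\|w\|_{-a}^2+m^2 .
\]
Since $2m=DM(u)w$ is conserved by the Hamiltonian flow,
\begin{equation}\label{dm}
dm=-2\gamma m\,dt+\sqrt{\gamma\vt}\,\re(\phi\,dW,w).
\end{equation}

\begin{lemma}\label{lem:crude}
For all $u_0\in H^k$ and $w_0\ne0$,
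\[
\EE\sup_{t\le1/\gamma}\Big|\log\frac{\cN_0(t)}{\cN_0(0)}\Big|^2\les\gamma^{-2}\,\Theta(u_0).
\]
\end{lemma}

\begin{proof}
Fix $R\ge2$, let $L=CR^4$ with $C$ large, and suppose that $\|u\|_k<2R$. By \eqref{tri}, $B$ maps $H^{-a}$ to $H^{-k}$ with norm $O(R^2)$. Together with \eqref{easy}, this shows that $B^2$ has norm at most $\frac12$ on $H^{-a}$. Hence $(1+B)^{-1}=(1-B)(1-B^2)^{-1}$ and its first three derivatives in $u$ have norm $O(R^C)$ on $H^{-a}$.

Let $\widetilde w=(1+B)^{-1}w$. By \eqref{homological}, along the Hamiltonian flow,
\[
\partial_t\widetilde w=i\partial_x^2\widetilde w+(1+B)^{-1}\big(A^0w+A^\le w+A^>B\widetilde w-B'\widetilde w\big).
\]
By \eqref{res} and Lemma~\ref{lem:tri}, the last term is $O(R^C\cN_0)$ in $H^{-a}$. Lemma~\ref{lem:ito} and \eqref{dm} now show that $X=(e^{-it\partial_x^2}\widetilde w,m)$ satisfies $dX=\cO(R^C\|X\|)$ in $H^{-a}\times\R$. Also, $\|X\|$ and $\cN_0$ agree up to a factor $O(R^C)$.

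Let $\Xi_0$ be the supremum in the statement, without the square, and let $R_*=1+\sup_{t\le1/\gamma}\|u(t)\|_k$. By \eqref{BDG} and \eqref{logito},
\[
\EE\big[\Xi_0^4\ind_{R_*\le R}\big]\les R^C\gamma^{-4}.
\]
Proposition~\ref{prop:theta} gives $\PP(R_*\ge R/2)\les_qR^{-q}\Theta(u_0)$ for any fixed $q$, once $\vt$ is small. We apply the Cauchy--Schwarz inequality on $\{R/2\le R_*\le R\}$ and sum over dyadic $R$.
\end{proof}

\begin{lemma}\label{lem:norms}
Let $\lambda_s=\limsup_{t\to\infty}\frac1t\log\|w(t)\|_s$. Almost surely,
\begin{equation}\label{trivial}
\limsup_{t\to\infty}\frac1t\log\|J_t\|_{L^2\to L^2}\le-\gamma+C\vt
\end{equation}
and $\lambda_0\le\max(0,\lambda_{-a})$.
\end{lemma}

\begin{proof}
From \eqref{lin}, $\partial_t\log\|w\|_0\le-\gamma+2\|u\|_{L^\infty}^2\le-\gamma+C\vt Y^2$. Thus \eqref{trivial} follows from \eqref{average}. In particular, $\lambda_0<\infty$.

Now take $L=0$ and $w^\flat=w-Bw$. Along the Hamiltonian flow,
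\[
\partial_tw^\flat=i\partial_x^2w^\flat+A^0w-BAw-B'w .
\]
Let $R=1+\|u(t)\|_k$. We use \eqref{res}, the bound \eqref{tri} with $s=1$, and the boundedness of $A$ on $H^{-1}$. By Lemma~\ref{lem:ito},
\[
dw^\flat=(i\partial_x^2-4i\kappa M-\gamma)w^\flat\,dt+\cO(R^C\|w\|_{-1})\quad\text{in }L^2 .
\]
Hence $d\|w^\flat\|_0^2=-2\gamma\|w^\flat\|_0^2\,dt+\cO(R^C\|w\|_{-1}\|w\|_0)$. We have $\log R=o(t)$ and $\|w-w^\flat\|_0\les R^2\|w\|_{-1}$. Integrating, and applying the law of the iterated logarithm to the martingale part, we obtain
\[
2\lambda_0\le\max(0,\lambda_0+\lambda_{-1}).
\]
If $\lambda_0>0$, this and interpolation give $\lambda_0\le\lambda_{-1}\le(1-\frac1a)\lambda_0+\frac1a\lambda_{-a}$.
\end{proof}

\section{Local-in-time expansion}\label{sec:local}

Introduce the parameters
\[
\eps:=\vt^{1/2},\qquad\mu:=(\vt/\gamma)^{1/3},\qquad\eta:=\eps+\mu^{-1}.
\]
Then $\Lambda=\gamma\mu^2=\eps^2/\mu$. By the choice of $c_0$ and $C_0$ in \eqref{range}, we can make $\eta$ as small as we wish. From now on, all processes are functions of the time $\tau=\Lambda t$, and $W$ denotes the rescaled Wiener process. In this time, the damping is $\mu^{-2}$ and the noise amplitude is $\eps/\mu$.

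\subsection{An adapted norm}
For $u\in\cB$, set
\begin{gather*}
z:=\eps^{-1}\Phi(u),\qquad v:=D\Phi(u)w,\qquad\fm:=m/\eps,\\
h_n:=-\frac\mu\eps D\omega_n^*(u)w,\qquad g_n:=-\frac\mu\eps D\omega_n(u)w=h_n-8\kappa\mu\fm .
\end{gather*}
Writing $zg$ for the sequence $(z_ng_n)$, define
\[
\cN^2:=\|v\|_{-a}^2+\|zg\|_{-a}^2+\fm^2 .
\]
For $u\notin\cB$ we put $\cN:=\cN_0$. Since $a+k\ge2$, any two sequences satisfy
\begin{equation}\label{product}
\|zg\|_{-a}\les\|z\|_k\sup_n\jb n^{-2}|g_n| .
\end{equation}
Hence, by Lemma~\ref{lem:dual},
\begin{equation}\label{compare}
\cN_0\les\cN\les\gamma^{-1}\cN_0 .
\end{equation}

Let $\tau_\cB$ be the first time at which $\|u\|_k\ge\rho$. Before this time, we multiply $z_n$ and $v_n$ by $\exp\big(i\Lambda^{-1}\int_0^\tau\omega_n\,d\tau'\big)$ and keep the same names. This changes neither $\cN$ nor $v_n/z_n$. Define the local martingales
\[
Q:=8\kappa\int_0^\tau\re(\phi\,dW,w),\qquad Z_n:=4\kappa\phi_n\int_0^\tau\re(\overline{w_n}\,d\beta_n).
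\]
The $Z_n$ are mutually orthogonal.

\begin{lemma}\label{lem:system}
Up to time $\tau_\cB$, we have
\begin{align}
dz&=\cO(\mu^{-1}Y)&&\text{in }H^k,\label{dz}\\
dv&=izg\,d\tau+\cO(\eta\cN)&&\text{in }H^{-a},\label{dv}\\
d\fm&=\cO(\eta\cN),\label{dfm}\\
dg_n&=dZ_n-dQ+\cO(\eta\jb n^2Y\cN),\label{dg}\\
d(zg)&=\cO(Y^2\cN)&&\text{in }H^{-a}.\label{dzg}
\end{align}
Consequently,
\begin{equation}\label{dlogN}
d\log\cN=\cO(Y^4).
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemmas~\ref{lem:ito} and~\ref{lem:dual}. Before the rotation, the Hamiltonian flow gives
\[
\partial_\tau z_n=-i\Lambda^{-1}\omega_nz_n,\qquad\partial_\tau v_n=-i\Lambda^{-1}\omega_nv_n+iz_ng_n .
\]
The damping, the noise and the It\^o correction contribute the errors in \eqref{dz} and \eqref{dv}. From \eqref{dm},
\[
d(8\kappa\mu\fm)=dQ-16\kappa\mu^{-1}\fm\,d\tau,
\]
which gives \eqref{dfm}.

The quantity $h_n$ is the differential of a conserved quantity, so it is conserved by the Hamiltonian flow. Since $D\omega_n^*(0)=0$, its drift is bounded by
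\[
\frac\mu\eps\,\mu^{-2}\jb n^2\big(\|u\|_k+\eps^2\big)\|w\|_{-a}\les\mu^{-1}\jb n^2Y\cN .
\]
Its martingale part is $-D^2\omega_n^*(u)[\phi\,dW,w]$. Replacing $u$ by $0$ in this expression gives $dZ_n$, by \eqref{taylor}, and costs $\cO(\jb n^2\eps Y\cN)$. This proves \eqref{dg}.

In particular, $dg_n=\cO(\jb n^2Y\cN)$, while $|g_n|\les\mu\jb n^2Y\cN$. The product rule, \eqref{dz} and \eqref{product} now give \eqref{dzg}. Finally, \eqref{dlogN} is \eqref{logito} applied to $(v,zg,\fm)$.
\end{proof}

\subsection{The low modes}
For a large integer $N$, let $r=N^{-5a-3}$ and
\[
\cG_N:=\big\{u\in\cB:\ Y\le N,\ |z_n|\ge r\text{ for }1\le n\le N\big\}.
\]
For the rest of this section, $u_0\in\cG_N$, $\cN(0)=1$, and $\eta$ is small depending on $N$. All statements are uniform over such data.

For $1<L\le\infty$, let $\sigma_L$ be the first time at which $\|z(\tau)-z(0)\|_k\ge\eta^{1/2}$ or $\cN(\tau)\ge L$. Up to this time $Y\les N$, so $\sigma_L\le\tau_\cB$. By \eqref{dz}, \eqref{dlogN} and \eqref{BDG},
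\begin{equation}\label{stop}
\lim_{L\to\infty}\limsup_{\eta\to0}\PP(\sigma_L\le T)=0\qquad\text{for every }T.
\end{equation}
For finite $L$, we write $\fo$ for a differential $\cO(C_{N,L}\eta^{1/2})$ or for a quantity bounded by $C_{N,L}\eta^{1/2}$.

For $1\le n\le N$, let $s_n:=\im(v_n/z_n)$. Up to time $\sigma_L$, we have $|g_n|\les_NL$. Dividing the definition of $g_n$ by $\mu$ and using \eqref{taylor}, we find $\re(\overline{z_n}v_n)=2\fm+\fo$. Also, $|w_n|=|v_n|+\fo$. Therefore Lemma~\ref{lem:system} yields
\begin{equation}\label{model}
\begin{gathered}
ds_n=g_n\,d\tau+\fo,\qquad dg_n=dZ_n-dQ+\fo,\\
\frac{d\jb{Z_n}}{d\tau}=\nu_n^2\Big(s_n^2+\frac{4\fm^2}{|z_n(0)|^4}\Big)+\fo,\qquad
\frac{d\jb Q}{d\tau}\sim\|v\|_{-a}^2,
\end{gathered}
\end{equation}
where $\nu_n:=4\phi_n|z_n(0)|$. The last relation uses both bounds in \eqref{phi}.

We first show that every tangent vector excites the low modes.

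\begin{lemma}\label{lem:feed}
Let $\pi_0>0$. There is $\delta_0=\delta_0(N,\pi_0)>0$ such that, for small $\eta$ and $1\le n<n'\le N$,
\[
\PP\big(|g_n(\tau)-g_{n'}(\tau)|\ge\delta_0\text{ for some }\tau\le1\wedge\sigma_\infty\big)\ge1-\pi_0 .
\]
\end{lemma}

\begin{proof}
Suppose not. By \eqref{stop}, there are $L<\infty$, indices $n\ne n'$, a sequence of data and parameters with $\eta_j\to0$, and events $E_j\subset\{\sigma_L>1\}$ such that
\[
\PP(E_j)\ge\pi_0/2,\qquad\sup_{\tau\le1}|g_n-g_{n'}|\le1/j\quad\text{on }E_j.
\]
Stop all processes at $\sigma_L$. Call a process $X$, depending on $j$, \emph{negligible} if $\ind_{E_j}\sup_{\tau\le1}\|X\|\to0$ in probability. Integrals of $\fo$ are negligible. We use three facts.

\noindent(a) A continuous local martingale $Z$ starting at $0$ is negligible if and only if $\jb Z$ is. Indeed, optional stopping gives
\[
\PP\Big(\sup_{\tau\le1}|Z|<x,\ \jb Z_1>y\Big)\le\frac{x^2}y,\qquad
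\PP\Big(\sup_{\tau\le1}|Z|>x,\ \jb Z_1<y\Big)\le\frac y{x^2}.
\]

\noindent(b) If $dX=\cO(C_{N,L})$ and $\int_0^\tau\|X\|^2d\tau'$ is negligible, then so is $X$.

\noindent(c) If $dX=\cO(C_{N,L})$ and $\int_0^\tau X\,d\tau'$ is negligible, then so is $X$.

\noindent For (b) and (c), the BDG inequality and Kolmogorov's criterion show that the $C^{1/3}$-seminorm of $X$ is bounded in probability. It then suffices to compare $X$ with its averages over short intervals.

By \eqref{model}, $Z_n-Z_{n'}$ is negligible. By (a) and orthogonality, so are $\jb{Z_n}$ and $Z_n$. The formula for $\jb{Z_n}$ and (b) show that $s_n$ and $\fm$ are negligible. By (c), $g_n$ is negligible, and then so is $Q$, by the equation for $g_n$.

Applying (a) and (b) to $Q$, we see that $v$ is negligible in $H^{-a}$. By \eqref{dv}, \eqref{dzg} and (c), so is $zg$. Thus $\cN$ is negligible. This contradicts $\cN(0)=1$ and $\PP(E_j)\ge\pi_0/2$.
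\end{proof}

\subsection{A robust instability}
We have little control on $Q$, but it is common to all the equations in \eqref{model}. Subtracting the mean over a group of modes removes it. The mean phase still enters the quadratic variations, and the next lemma allows it to be arbitrary.

Let $\Pi$ be the orthogonal projection of $\R^K$ onto the space $\R^K_0$ of vectors with zero sum, and let $\mathbf e_n$ be the standard basis. Call $b\in\R^K$ \emph{$\delta$-admissible} at $x\in\R_0^K$ if there are $\bar s,\varrho\in\R$ such that
\[
\big|b_n-(x_n+\bar s)^2-\varrho^2\big|\le\delta\big((x_n+\bar s)^2+\varrho^2\big)\qquad\text{for all }n.
\]
For functions of $(x,y)\in\R_0^K\times\R_0^K$, set
\[
\cA_b:=(y-x)\cdot(\nabla_x+\nabla_y)+2\sum_nb_n(\Pi\mathbf e_n\cdot\nabla_y)^2 .
\]

\begin{lemma}\label{lem:lyap}
There are absolute constants $K\ge2$ and $\delta,\chi,c_*>0$, and a smooth positive function $\Psi$ on $(\R_0^K\times\R_0^K)\setminus\{0\}$, homogeneous of degree $-2\chi$, such that $\cA_b\Psi(x,y)\le-c_*\Psi(x,y)$ whenever $b$ is $\delta$-admissible at $x$.
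\end{lemma}

\begin{proof}
Put $\sx=|x|^2$, $\sy=|y|^2$ and $\sd=(\sy-\sx)/(\sx+\sy)$. For $0<\iota\le\frac1{32}$, let
\[
F:=\log(\sx+\sy)+\iota\,\sd^2 .
\]
By scaling we may compute at a point where $\sx+\sy=1$. There,
\[
F_\sx=1-4\iota\sd\sy,\qquad F_\sy=1+4\iota\sd\sx,\qquad F_{\sy\sy}=-1+8\iota\sx^2-8\iota\sd\sx .
\]
In particular, $F_\sy\ge\frac78$ and $-2\le F_{\sy\sy}\le0$. With $\Sigma=\sum y_n^2b_n$, we have
\[
\cA_bF=2(F_\sx x+F_\sy y)\cdot(y-x)+4F_\sy\Big(1-\frac1K\Big)\sum_nb_n+8F_{\sy\sy}\Sigma .
\]
Let $\zeta^2=\bar s^2+\varrho^2$, $\delta\le\frac14$ and $K\ge1/\delta$. Since $\sum x_n=0$, admissibility gives
\[
\sum_nb_n\ge(1-\delta)(\sx+K\zeta^2).
\]
It also gives $b_n\le\sx+3\delta+4\zeta^2/\delta$, so $\Sigma\le\sx\sy+3\delta+4\zeta^2/\delta$. Therefore, with an absolute constant $C$,
\begin{align*}
\cA_bF\ge{}&\big[2(\sy-\sx)+4\sx-8\sx\sy\big]+64\iota\,\sx^3\sy\\
&-C\iota|\sd|-C\delta+(K-64/\delta)\zeta^2 .
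\end{align*}
The expression in square brackets equals $2\sd^2$. Also, $64\sx^3\sy=4(1-\sd)^3(1+\sd)\ge4-C|\sd|$. Completing the square in $|\sd|$, we get
\[
\cA_bF\ge4\iota-C\iota^2-C\delta+(K-64/\delta)\zeta^2 .
\]
Choose $\iota$ small, then $\delta$ small, then $K$ large, so that $\cA_bF\ge2\iota(1+\zeta^2)$.

Now let $\Psi=e^{-\chi F}$. Then
\[
\cA_b\Psi=\Psi\big(-\chi\cA_bF+8\chi^2F_\sy^2\Sigma\big).
\]
Since $\Sigma\les_\delta1+\zeta^2$, the claim holds with $c_*=\chi\iota$ when $\chi$ is small.
\end{proof}

\begin{proposition}\label{prop:expand}
There is $c_2>0$ such that the following holds for all large $N$, with $\ell_N:=c_2N^{-4a-2}$. For each $\pi_0>0$ there are $T\ge1$ and $\eta_0>0$ such that, if $\eta\le\eta_0$, $u_0\in\cG_N$ and $w_0\ne0$, then
\[
\PP\big(\tau_\cB>T,\ \cN(T)\ge e^{\ell_NT}\cN(0)\big)\ge1-3\pi_0 .
\]
\end{proposition}

\begin{proof}
By linearity we may assume that $\cN(0)=1$. The points $(\log\phi_n,\log|z_n(0)|)$, $1\le n\le N$, lie in a square of side $O(\log N)$. For large $N$, the pigeonhole principle gives a set $S$ of $K$ indices for which these points lie in a square of side $\delta/100$. Fix $n_0\in S$ and define $\alpha$ by $4\alpha^3=\nu_{n_0}^2$. Then
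\begin{equation}\label{alpha}
N^{-4a-2}=(N^{-a}r)^{2/3}\les\alpha\les N .
\end{equation}
Set
\[
x:=\Pi(s_n)_{n\in S},\qquad y:=x+\alpha^{-1}\Pi(g_n)_{n\in S}.
\]
Up to time $\sigma_\infty$, we have $|(x,y)|\les_N\cN$. Up to time $\sigma_L$, \eqref{model} gives
\begin{gather*}
dx=\alpha(y-x)\,d\tau+\fo,\\
dy=\alpha(y-x)\,d\tau+\alpha^{-1}\sum_{n\in S}\Pi\mathbf e_n\,dZ_n+\fo,
\end{gather*}
and $d\jb{Z_n}=(4\alpha^3b_n+\fo)\,d\tau$. Here $b$ is $\delta$-admissible at $x$, with $\bar s$ the mean of $(s_n)_{n\in S}$ and $\varrho=2\fm|z_{n_0}(0)|^{-2}$.

Fix two indices $n<n'$ in $S$, and let $\tau_1$ be the first time at which $|g_n-g_{n'}|\ge\delta_0$. By Lemma~\ref{lem:feed}, $\tau_1\le1\wedge\sigma_\infty$ with probability at least $1-\pi_0$. At that time $\Psi(x,y)\le A_0$, for a constant $A_0=A_0(N,\pi_0)$.

Let $T\ge1$, to be fixed below, and choose $L$ by \eqref{stop} so that $\PP(\sigma_L\le T)\le\pi_0$. On the event $\{\tau_1\le1\wedge\sigma_L\}$, consider
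\[
X(\tau):=e^{c_*\alpha(\tau-\tau_1)/2}\,\Psi(x(\tau),y(\tau)),\qquad\tau\ge\tau_1,
\]
stopped at $T\wedge\sigma_L$ or upon reaching $A_0/\pi_0$. Until then, $(x,y)$ stays in a compact set which does not contain $0$ and does not depend on $\eta$. The drift of $\Psi(x,y)$ is thus $\alpha\cA_b\Psi+O(\eta^{1/2})$, with a constant depending on $N$, $\pi_0$ and $L$. By Lemma~\ref{lem:lyap}, $X$ is a positive supermartingale for small $\eta$. Hence it reaches $A_0/\pi_0$ with probability at most $\pi_0$.

With probability at least $1-3\pi_0$, we therefore have $\sigma_L>T$ and
\[
\Psi(x(T),y(T))\le\frac{A_0}{\pi_0}\,e^{-c_*\alpha(T-1)/2}.
\]
By homogeneity, this implies
\[
\log\cN(T)\ge\frac{c_*\alpha}{4\chi}(T-1)-C_{N,\pi_0}.
\]
The last constant does not depend on $T$ or $L$. In view of \eqref{alpha}, it remains to take $T$ large.
\end{proof}

\section{Global-in-time growth}\label{sec:global}

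Theorem~\ref{thm:stable} follows at once from \eqref{trivial}. We now chain the intervals of Proposition~\ref{prop:expand} by means of the bounds of Section~\ref{sec:apriori}.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
The constants will be chosen in the order $N$, $\pi_0$, $T$, and finally $c_0$ and $C_0$. In particular, we may assume that $\eta\le\eta_0$, $\eps N\le\rho$ and $T\le\mu^2$. The last condition says that $[0,T]$ corresponds to an interval of length at most $1/\gamma$ in the original time. Set
\[
\xi_\tau:=\log\frac{\cN(\tau+T)}{\cN(\tau)},\qquad
\Xi_\tau:=\sup_{0\le\tau'\le T}\Big|\log\frac{\cN(\tau+\tau')}{\cN(\tau)}\Big| .
\]

\smallskip\noindent\textbf{Step 1: one interval.}
Let $u_0\in H^k$ and $w_0\ne0$ be arbitrary. By Lemma~\ref{lem:crude} and \eqref{compare},
\begin{equation}\label{Xi}
\EE\,\Xi_0^2\les\gamma^{-2}\Theta(u_0).
\end{equation}
By the upper bound in \eqref{range}, we have $\Theta\ge e^{c/\vt}\ge\gamma^{-4}$ when $\|u\|_k\ge\rho$. Thus \eqref{moment} gives $\PP(\tau_\cB\le T)\les\gamma^4\Theta(u_0)$. Let $\xi^*=\log\big(\cN(T\wedge\tau_\cB)/\cN(0)\big)$. By the Cauchy--Schwarz inequality,
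\[
\EE|\xi_0-\xi^*|\le2\,\EE\big[\Xi_0\ind_{\tau_\cB\le T}\big]\les\gamma\,\Theta(u_0).
\]
Moreover, \eqref{dlogN}, \eqref{BDG} and Proposition~\ref{prop:theta} give
\[
\EE|\xi^*|^2\les T^2\,\Theta(u_0).
\]
On $\cG_N$ we have $\cE\les\vt N^2$, and so $\Theta\le C_N$. For $u_0\in\cG_N$, Proposition~\ref{prop:expand} then yields
\[
\EE\,\xi^*\ge(1-3\pi_0)\ell_NT-C_N\pi_0^{1/2}T\ge\tfrac12\ell_NT,
\]
once $\pi_0$ is small depending on $N$.

Let $(\mathcal F_\tau)$ be the filtration of $W$. Combining these bounds with the Markov property of $(u,w)$, we obtain
\begin{equation}\label{onestep}
\tfrac12\ell_N-C\Theta^{1/2}\ind_{\cG_N^c}-C\gamma\Theta\ \le\ \frac1T\,\EE[\xi_\tau\,|\,\mathcal F_\tau]\ \le\ C\Theta .
\end{equation}
Here the functions are evaluated at $u(\tau)$, and $C$ does not depend on $N$ or $T$.

\smallskip\noindent\textbf{Step 2: time averages.}
By Lemma~\ref{lem:small} and Proposition~\ref{prop:theta}, almost surely,
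\[
\av\ind_{\cG_N^c}\les\sum_{n=1}^Nr^2\phi_n^{-2}+N^{-8a-5}\av Y^{8a+5}\les N^{-8a-5}.
\]
By the Cauchy--Schwarz inequality and \eqref{average}, the lower limit of the time averages of the left-hand side of \eqref{onestep} is at least
\[
\tfrac12c_2N^{-4a-2}-CN^{-4a-\frac52}-C\gamma .
\]
We fix $N$ so large that the second term is at most $\ell_N/8$. Since $\gamma\le\vt\le\eta^2$, the third is also at most $\ell_N/8$ for small $\eta$. The displayed quantity is then at least $\ell_N/4$.

\smallskip\noindent\textbf{Step 3: conclusion.}
By \eqref{Xi}, \eqref{moment} and the Markov property, $\sup_\tau\EE\,\Xi_\tau^2<\infty$. Hence the random variables
\[
\int_{jT}^{(j+1)T}\big(\xi_\tau-\EE[\xi_\tau\,|\,\mathcal F_\tau]\big)\,d\tau
\]
are bounded in $L^2$. Those with even $j$ form a martingale difference sequence, as do those with odd $j$. Their averages therefore tend to zero almost surely. The Borel--Cantelli lemma also gives $\Xi_{jT}=o(j)$, so that
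\[
\frac1T\int_0^{jT}\xi_\tau\,d\tau=\log\cN(jT)+o(j).
\]
From \eqref{onestep}, Step 2 and \eqref{average}, we conclude that almost surely
\[
\frac{\ell_N}4\le\liminf_{\tau\to\infty}\frac{\log\cN(\tau)}\tau\le\limsup_{\tau\to\infty}\frac{\log\cN(\tau)}\tau\le C .
\]
We return to the time $t=\tau/\Lambda$. By \eqref{compare},
\[
\|w\|_{-a}\les\cN\les\gamma^{-1}(1+\|u\|_k)\|w\|_{-k}.
\]
The second inequality and \eqref{average} give the lower bound in $H^{-k}$, and hence in $L^2$. The first gives $\lambda_{-a}\le C\Lambda$, and the upper bound in $L^2$ follows from Lemma~\ref{lem:norms}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} P.~Baxendale, L.~Goukasian, \emph{Lyapunov exponents for small random perturbations of Hamiltonian systems}, Ann. Probab. 30 (2002).

\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal, S.~Punshon-Smith, \emph{A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}, Invent. Math. 227 (2022).

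\bibitem{BPS} J.~Bedrossian, S.~Punshon-Smith, \emph{Chaos in stochastic 2d Galerkin--Navier--Stokes}, Comm. Math. Phys. 405 (2024).

\bibitem{BKM} M.~Berti, T.~Kappeler, R.~Montalto, \emph{Large KAM tori for perturbations of the defocusing NLS equation}, Ast\'erisque 403 (2018).

\bibitem{dBD} A.~de Bouard, A.~Debussche, \emph{The stochastic nonlinear Schr\"odinger equation in $H^1$}, Stochastic Anal. Appl. 21 (2003).

\bibitem{CE} D.~Chemnitz, M.~Engel, \emph{Positive Lyapunov exponent in the Hopf normal form with additive noise}, Comm. Math. Phys. 402 (2023).

\bibitem{CXZ} Y.~Chen, S.~Xiang, Z.~Zhang, \emph{Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise}, arXiv:2604.05911.

\bibitem{CM} K.~Cheung, R.~Mosincat, \emph{Stochastic nonlinear Schr\"odinger equations on tori}, Stoch. Partial Differ. Equ. Anal. Comput. 7 (2019).

\bibitem{DO} A.~Debussche, C.~Odasso, \emph{Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation}, J. Evol. Equ. 5 (2005).

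\bibitem{ET} M.~B.~Erdo\u{g}an, N.~Tzirakis, \emph{Talbot effect for the cubic non-linear Schr\"odinger equation on the torus}, Math. Res. Lett. 20 (2013).

\bibitem{GK} B.~Gr\'ebert, T.~Kappeler, \emph{The defocusing NLS equation and its normal form}, European Mathematical Society, 2014.

\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati, J.~Yoo, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, preprint, 2024.

\bibitem{KLTZ} T.~Kappeler, P.~Lohrmann, P.~Topalov, N.~T.~Zung, \emph{Birkhoff coordinates for the focusing NLS equation}, Comm. Math. Phys. 285 (2009).

\bibitem{KST1} T.~Kappeler, B.~Schaad, P.~Topalov, \emph{Semi-linearity of the nonlinear Fourier transform of the defocusing NLS equation}, Int. Math. Res. Not. (2016).

\bibitem{KST2} T.~Kappeler, B.~Schaad, P.~Topalov, \emph{Scattering-like phenomena of the periodic defocusing NLS equation}, Math. Res. Lett. 24 (2017).

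\bibitem{KP} S.~Kuksin, A.~Piatnitski, \emph{Khasminskii--Whitham averaging for randomly perturbed KdV equation}, J. Math. Pures Appl. 89 (2008).

\bibitem{LMSW} Y.~Li, D.~McLaughlin, J.~Shatah, S.~Wiggins, \emph{Persistent homoclinic orbits for a perturbed nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 49 (1996).

\bibitem{LLS} R.~Liu, K.~Lu, L.~Shi, \emph{Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise}, arXiv:2609.08645.

\bibitem{NP} V.~Nersesyan, T.~Pan, \emph{Polynomial mixing for the weakly damped stochastic nonlinear Schr\"odinger equation on the whole space}, arXiv:2609.08935.

\bibitem{PW} M.~Pinsky, V.~Wihstutz, \emph{Lyapunov exponents of nilpotent It\^o systems}, Stochastics 25 (1988).

\bibitem{Sh} J.~Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Zh} P.~Zhidkov, \emph{Korteweg--de Vries and nonlinear Schr\"odinger equations: qualitative theory}, Lecture Notes in Math. 1756, Springer, 2001.

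\end{thebibliography}

\end{document}
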